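# The Space Complexity of High Frequency Moments

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every fixed $p>2$ and every $\varepsilon$, we determine up to a constant factor the number of bits needed to $(1\pm\varepsilon)$-approximate the frequency moment $F_p$ in one pass. For insertion-only streams of polynomial length and $\varepsilon\ge n^{-1/p}$, the answer is $\Theta(n^{1-2/p}\varepsilon^{-2})$ bits, with no logarithmic factor. In this range a matching upper bound was known only for $p>3$ and constant $\varepsilon$. For streams with deletions, we prove that Ganguly's 2015 algorithm is optimal for every $\varepsilon$.

## 1. Introduction

A stream of at most $m$ updates defines a vector $f\in\mathbb Z^n$. In the *insertion-only* model of Alon, Matias and Szegedy [AMS], each update adds $1$ to a coordinate. In the *turnstile* model it adds $\pm1$. After one pass, the algorithm must output $F_p=\sum_i|f_i|^p$ within a factor $1\pm\varepsilon$, with probability at least $2/3$.

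Space is the worst-case number of bits kept between updates, including all stored random bits. Throughout, $p>2$ is fixed, $0<\varepsilon\le1/2$, and $n$ is large in terms of $p$. Implied constants depend only on $p$.

### Previous results

The exponent $1-2/p$ was determined by the lower bounds of [BJKS, CKS] and the algorithm of Indyk and Woodruff [IW].

**Turnstile streams.** The best upper bound is Ganguly's [G] (see also [GW]):
$$O\big(n^{1-2/p}(\varepsilon^{-2}+\varepsilon^{-4/p}\log n)\log(nm)\big)\ \text{bits}.$$
The best lower bound is due to Jiang, Liu and Yu [JLY], building on [LW, ANPW, GW, GLWYZ]. For sufficiently small $\varepsilon$ and $m$ at least a large polynomial in $n$, it is
$$\Omega\big(\min\{n,\ n^{1-2/p}(\varepsilon^{-2}+\varepsilon^{-2/p}\log n)\}\log m\big).\tag{1}$$
These bounds match for constant $\varepsilon$ and for $n^{-1/p}\le\varepsilon\le(\log n)^{-p/(2p-4)}$, but not in between.

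**Insertion-only streams.** Woodruff and Zhou [WZ] proved a lower bound of $\Omega(n^{1-2/p}\varepsilon^{-2})$ for $\varepsilon=\Omega(n^{-1/p})$. They describe the exact complexity as an open question dating back to [AMS]. On streams of polynomial length, Ganguly's bound exceeds theirs by a factor between $\log n$ and $\log^2n$.

Braverman, Katzman, Seidell and Vorsanger [BKSV] achieved $O(n^{1-2/p})$ bits for $p>3$ and constant $\varepsilon$. The dependence of their algorithm on $\varepsilon$ is listed in [WZ] as $\varepsilon^{-20}$. To our knowledge, no tight bound was known for $2<p\le3$, even at constant accuracy. The case $p=2$ was settled by Braverman and Zamir [BZ], and there a logarithmic factor is necessary.

### New results

**Theorem 1.** For all $m\ge2n$, the insertion-only space complexity of $F_p$ is
$$\Theta\Big(n\log\big(1+\min\{\varepsilon^{-2}n^{-2/p},\,m/n\}\big)+\log\log m\Big).$$
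In particular, it is $\Theta(n^{1-2/p}\varepsilon^{-2}+\log\log m)$ whenever $\varepsilon\ge n^{-1/p}$.

**Theorem 2.** There is a constant $C$ such that, for all $m\ge n^C$, the turnstile space complexity of $F_p$ is
$$\Theta\big(\min\{n,\ n^{1-2/p}(\varepsilon^{-2}+\varepsilon^{-4/p}\log n)\}\log m\big).$$

The main contribution is the upper bound in Theorem 1. Its lower bound follows from [WZ] and elementary encoding arguments. In Theorem 2, the new part is the term $\varepsilon^{-4/p}\log n$ in the lower bound. We do not optimize update time.

### Ideas and their sources

Section 2 constructs a filter that notices an item after about $T$ occurrences while spending $O(1)$ bits per sample on average. It uses sample-and-hold [EV], together with the idea from [BKSV] of sampling by hashing and lengthening fingerprints as counts grow. Random eviction and a covering argument for bursts make it work for all $p>2$, with the optimal dependence on accuracy.

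Section 3 turns the filter into frequency estimates. These are biased, and removing bias is the difficulty that the Taylor polynomial estimator of [G] was built for. Section 4 shows that the bias need not be removed: in the recursive estimator of Braverman and Ostrovsky [BO], every error is multiplied by a random sign. Woodruff, Xie and Zhou [WXZ] use a different telescoping construction for a similar purpose.

Section 6 uses the stream distribution of [JLY] and the one-spike $\chi^2$ method of [ANPW]. We use a different pair of hard distributions, and we pass from streams to a Gaussian testing problem by a short entropy argument.

### Notation

Put $\gamma=1-2/p$ and $r=\min\{3,(p+2)/2\}$, so that $2<r<p$. Logarithms are binary. There are $\binom{U+A}{U}$ vectors of $U$ nonnegative integers with sum at most $A$, so such a vector can be stored in
$$O\big(\min\{A\log(2+U/A),\ U\log(2+A/U)\}\big)\ \text{bits}.\tag{2}$$
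This applies in particular to subsets of $[U]$ of size at most $A$.

## 2. The filter

**Lemma 3.** Let $N\ge n$, $1\le T\le N^{1/r}$ and $k=N/T^2$. There is a one-pass algorithm using $O(k)$ bits that, on reading an insertion, may *report* it. If the frequency vector $x$ of its input satisfies $\sum_i x_i^r\le N$, then:

- **(a)** For each item $i$ and integer $1\le y\le x_i$, the probability that none of the first $y$ occurrences of $i$ is reported is $O(T/y)$.
- **(b)** With probability $1-N^{-\Omega(1)}$, there are $O(k/\log(2T))$ reports.

For intuition, suppose that $i$ occurs $T$ times, evenly spaced among $N$ otherwise distinct updates. Sample updates at rate $1/T$, and drop a sample unless it recurs within about $N/T$ steps. This catches $i$ with constant probability while holding about $k$ samples at a time. We must avoid storing the names of the samples, and we must handle arbitrary orders.

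Write $a_t$ for the item at time $t$. The hypothesis implies that there are at most $N$ updates, and the algorithm ignores any further ones. Note that $k\ge N^{1-2/r}$.

### 2.1 The algorithm

Let $W=4^{Z+1}$ be the power of $4$ in $[N/T,4N/T)$, and let $L=\lceil\log T\rceil$. For $0\le z\le Z$ and $s\ge0$, put
$$w_z=4^{Z-z},\qquad K_z=\lceil k/2^z\rceil,\qquad D_s=2\cdot4^sW,\qquad k_s=\lceil k/(s+1)^3\rceil.$$
Let $\theta_z$ be the power of two with $2^z/(40T)<K_z\theta_z\le2^z/(20T)$. Then
$$\theta_zw_z\le\tfrac1{20},\qquad\text{and}\qquad D_s/w_z\le8\cdot16^s\quad\text{for }z\le s.$$

**Trials.** A *$z$-cell* is a time interval $(o,o+w_z]$, where the *origin* $o\ge0$ is a multiple of $w_z$. At the start of every $z$-cell we launch $K_z$ *trials* of *scale* $z$.

Each trial has a random set $H\subseteq[n]$ containing each item with probability $\theta_z$. It also has a uniform fingerprint $g(i)$ of $12(\max\{Z,L\}+1)$ bits for each item $i$, independent of whether $i\in H$. The pairs $(\mathbf 1[i\in H],g(i))$ are pairwise independent over $i$ and come from a seed of $O(\log N)$ bits. The seeds of the $N^{O(1)}$ trials are themselves pairwise independent, so a single $O(\log N)$-bit master seed determines all of them.

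A trial keeps a count $h$, initially $0$, and a string $\varphi$, initially empty. An update $a_t$ is a *hit* if $a_t\in H$ and $\varphi$ is a prefix of $g(a_t)$. On a hit, the trial does the following:

1. It increments $h$.
2. It sets its *level* to $s=\max\{z,\lfloor\log h\rfloor\}$, and sets $\varphi$ to the first $12(s+1)$ bits of $g(a_t)$.
3. If $h=2^{\max\{z,L\}}$, it reports the update and stops.

A running trial is discarded as soon as it misses one of these deadlines:

- $h\ge1$ by time $o+w_z$;
- $h\ge2^z$ by time $o+5w_z$;
- $h\ge2^{s+1}$ by time $o+D_s$, for each $s\ge z$.

These rules define the trial's *free run*, which depends only on its own seed and the stream.

**Pools.** A trial is *young* while $h<2^z$. Every other running trial is kept in *pool $s$*, where $s<L$ is its level. Before a trial enters pool $s$, draw a fresh uniform number $U\in[k_s]$. If the pool has a $U$-th member, in some fixed order, discard that member. We call this an *eviction*. Within a time step, trials are processed one at a time.

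Thus pool $s$ has at most $k_s$ members, and each entry evicts any given member with probability $1/k_s$. The actual run of a trial is an initial segment of its free run.

**Space.** Young trials of scale $z$ come from the five latest $z$-cells. We keep them in an array with $O(z+1)$ bits per trial.

A member of pool $s$ is described by its scale, the position of its cell relative to the current time, its index in $[K_z]$, and $(h,\varphi)$. There are $k2^{O(s+1)}$ possible descriptions. By (2), the pool can be stored as a set in $O((s+1)k_s)$ bits. The total is
$$O\Big(\log N+\sum_z(z+1)K_z+\sum_{s<L}(s+1)k_s\Big)=O(k+\log^2N)=O(k).$$

### 2.2 Few trials reach a large count

Fix a trial of scale $z\le s$. Call item $i$ *$s$-confusable* if some other item of $H$ occurs in $(o,o+D_s]$ and agrees with $i$ on the first $12(s+1)$ fingerprint bits. Pairwise independence gives
$$\Pr[i\text{ is }s\text{-confusable}\mid i\in H]\le D_s\theta_z2^{-12(s+1)}\le2^{-8s-12}.\tag{3}$$

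A *switch* is a hit whose item differs from that of the preceding hit. If a trial at level $s$ switches at time $t$, then $t\le o+D_s$, $a_t\in H$, and $a_t$ is $s$-confusable. So the expected number of free runs that switch from level $s$ at time $t$ is at most
$$\sum_{z\le s}\frac{D_s}{w_z}\,K_z\theta_z\,2^{-8s-12}\le\frac{2^{-3s}}T.\tag{4}$$

Let $\nu_s(t)$ be the expected number of free runs of scale at most $s$ whose count becomes $2^s$ at time $t$. Put $\Lambda_s=\sum_t\nu_s(t)$. We claim that
$$\Lambda_s=O\big((s+1)\,2^{-(r-1)s}N/T\big).\tag{5}$$

The moment hypothesis gives
$$M_s:=\sum_{i:\,x_i\ge2^{s-1}}x_i\le4N2^{-(r-1)s}.$$
Classify a run by its first $2^s$ hits.

*There is no switch.* The hits belong to one item $i\in H$ with $x_i\ge2^s$, and $i$ occurs at least $2^z$ times in $(o,o+5w_z]$. Each time lies in at most five such intervals. Hence, for given $i$ and $z$, at most $5x_i/2^z$ cells qualify. Multiplying by $K_z\theta_z$ and summing over $i$ and $z$ gives $O((s+1)M_s/T)$.

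*The last switch is at a time $t$ with $x_{a_t}\ge2^{s-1}$.* There are $M_s$ such times. Summing (4) over all levels gives $O(M_s/T)$.

*The last switch is at a time $t$ with $x_{a_t}<2^{s-1}$.* More than $2^{s-1}$ hits precede this switch, so it is made from level at least $s-1$. By (4), this case contributes $O(2^{-3s}N/T)$.

Since $r\le3$, this proves (5).

The number of free runs that report has mean at most
$$\sum_{s\ge L}\Lambda_s=O\big(NT^{-r}\log(2T)\big)=O\big(k/\log(2T)\big).$$
It is a sum of pairwise independent indicators, so Chebyshev's inequality proves (b).

### 2.3 Frequent items are reported

Fix $i$ and $y$. We may assume that $y\ge20T$. Let $t_1<\dots<t_y$ be the times of the first $y$ occurrences of $i$.

**Choosing scales.** For $j\le y$, let $z(j)$ be the largest $z\le Z$ such that
$$j+2^z-1\le y\qquad\text{and}\qquad t_{j+2^z-1}-t_j<4w_z.$$
The value $z=0$ always qualifies. We have
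$$j+2^{z(j)+1}\le j'\le y\quad\Longrightarrow\quad t_{j'}-t_j\ge w_{z(j)}.\tag{6}$$
If $z(j)<Z$, this follows from maximality and $4w_{z+1}=w_z$. Otherwise it follows from $w_Z=1$.

Start at $j=1$ and repeatedly replace $j$ by $j+2^{z(j)+1}$. Call the visited values $j\le y-2^L$ *anchors*, and give anchor $j$ weight $2^{z(j)}$. The total weight is at least $(y-2^L)/2\ge y/2-T$.

The *cell of $j$* is the $z(j)$-cell containing $t_j$. Write $o_j$ for its origin. By (6), distinct anchors of the same scale have distinct cells. For $z(j)\le s<L$, define
$$I_{j,s}=(o_j,\ t_{j+2^{s+1}-1}].$$

**Bounded overlap.** For every $s<L$ and every time $t$,
$$\sum_{\text{anchors }j:\ z(j)\le s,\ t\in I_{j,s}}2^{z(j)}\le2^{s+2}.\tag{7}$$
Indeed, if $t\in I_{j,s}$, then $t$ lies in the cell of $j$ or in $[t_j,t_{j+2^{s+1}-1}]$. The first case holds for at most one anchor per scale, and so contributes less than $2^{s+1}$. The anchors in the second case lie among $2^{s+1}$ consecutive integers. Their index blocks $[j,j+2^{z(j)+1})$ are disjoint and lie among $2^{s+2}$ consecutive integers, so they contribute at most $2^{s+1}$.

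Call an anchor *good* if $|I_{j,s}|\le D_s$ for all $z(j)\le s<L$. Summing (7) over $t$ shows that the other anchors have total weight at most
$$\sum_s2^{s+2}N/D_s\le4T.$$
The good anchors therefore have weight at least $y/4$.

**Clean trials.** Consider a trial launched by the cell of a good anchor $j$, and write $z=z(j)$. Call the trial *clean* if:

- $i\in H$;
- no other item of $H$ occurs in the cell; and
- $i$ is not $s$-confusable for any $z\le s\le\max\{z,L\}$.

By (3) and $\theta_zw_z\le1/20$, this has probability between $\theta_z/2$ and $\theta_z$.

In the free run of a clean trial, the hits are exactly the occurrences of $i$ after $o_j$. So, until it stops, its count is at least $h$ by time $t_{j+h-1}$. It meets the first two deadlines by the choice of its cell and of $z(j)$. It meets the others because $j$ is good. Hence it reports one of the first $y$ occurrences of $i$.

Let $X$ be the number of clean trials. Then $\mathbb EX\ge y/(320T)$, and $\operatorname{Var}X\le\mathbb EX$ by pairwise independence.

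**Evictions.** Let $B$ be the number of clean trials that are evicted. A clean trial of anchor $j$ can be in pool $s$ only during $I_{j,s}$. Given all the seeds, its probability of eviction from that pool is at most $1/k_s$ times the number of other free runs that enter the pool during $I_{j,s}$. By pairwise independence, conditioning on this trial being clean does not change the expectation of that number. Using (7) and then (5),
$$\mathbb EB\le\sum_j\frac{2^{z(j)}}T\sum_{s=z(j)}^{L-1}\frac{\sum_{t\in I_{j,s}}\nu_s(t)}{k_s}
\le\sum_{s<L}\frac{2^{s+2}\Lambda_s}{Tk_s}
=O\Big(\sum_s(s+1)^42^{-(r-2)s}\Big)=O(1).$$

If none of the first $y$ occurrences is reported, then $B=X$. The probability of this is at most
$$\Pr[X\le\mathbb EX/2]+\Pr[B\ge\mathbb EX/2]\le\frac{4+2\,\mathbb EB}{\mathbb EX}=O(T/y).$$
This proves (a), and Lemma 3. ∎

## 3. Approximating the frequency vector

We need a variant of Morris's counter [M] whose *additive* error stays bounded. Its steps shrink as the count grows.

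**Lemma 4.** For every $\sigma>0$ there is a randomized counter with the following properties. When its reading is $R$, it uses $O(\log(2+R/\sigma))$ bits. Its error at all times is at most a random variable $\xi$ that depends only on the counter's own coins and satisfies $\|\xi\|_{L^q}=O_q(\sigma)$ for every $q\ge2$.

*Proof.* Let $d_j$ be the least power of two that is at least $\max\{1,\sigma(j+1)^{-2/3}\}$. Start in state $0$. In state $j$, each increment moves the counter to state $j+1$ with probability $1/d_j$. The reading in state $j$ is $R_j=\sum_{a<j}d_a\ge\sigma j^{1/3}$, which gives the space bound.

The number of increments spent in state $j$ is a geometric variable $G_j$ with mean $d_j$. These variables are independent, and we regard them as drawn in advance. If $d_j=1$, then $G_j=1$. So in all cases $\|G_j-d_j\|_{L^q}=O_q(\sigma(j+1)^{-2/3})$.

These bounds are square-summable. By the Marcinkiewicz–Zygmund and Doob inequalities, $Y=\sup_j|\sum_{a<j}(G_a-d_a)|$ has $L^q$ norm $O_q(\sigma)$. If the state after $x$ increments is $j$, then
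$$\sum_{a<j}G_a\le x\le\sum_{a\le j}G_a-1.$$
Hence $|x-R_j|\le Y+d_j-1\le Y+2\sigma=:\xi$. ∎

**Proposition 5.** Let $0<\delta\le1$. For insertion-only streams of length $n^{O(1)}$, there is a one-pass algorithm using $O(n\log(1+\delta^{-2}n^{-2/p}))$ bits that outputs a vector $v$ with the following property. For an event $\mathcal E$ of probability $1-n^{-\Omega(1)}$,
$$\mathbb E\Big[\mathbf 1_{\mathcal E}\sum_i\big(|v_i|^p-|f_i|^p\big)^2\Big]=O(\delta^2F_p^2).\tag{8}$$

*Proof.* Put $T=\delta n^{1/p}$. The space budget is $O(n/T^2)$ if $T\ge1$, and $O(n\log(2+1/T))$ if $T<1$. The claim is trivial for the empty stream and is invariant under scaling. So we may repeat each update $n$ times and assume that $\|f\|_r\ge n$.

**Epochs.** A constant-factor approximation of $\|f\|_r$ can be computed in $n^{1-2/r}\log^{O(1)}n$ bits [IW, AKO]. Taking medians of $O(\log n)$ copies gives a *tracker*. With probability $1-1/n$, its estimate lies at all times between the current $\ell_r$ norm and twice that norm. Since $r<p$, the tracker uses $o(n^\gamma)$ bits. Fix its coins so that it is correct.

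Feed each update to the tracker first. The update belongs to *epoch $e$*, where $e\ge0$ is least such that $u_e=2^e$ is at least $n^{-1/r}$ times every estimate so far. There are $O(\log n)$ epochs, and their boundaries are now fixed. The frequency vector of the prefix ending with epoch $e$ has $\ell_r$ norm at most $n^{1/r}u_e$. The last value $u$ of $u_e$ satisfies
$$u\le4n^{-1/r}\|f\|_r\le4n^{-1/p}\|f\|_p.\tag{9}$$

**The algorithm.** Initially $v=0$. In epoch $e$, do the following.

1. If $T<1$, *admit* all items at the start. Otherwise, start three independent filters with parameters $T$ and $N=C_1n$, where $C_1$ is a large constant. Pass each update to each filter independently with probability $1/u_e$. Admit an item when a filter first reports it.
2. Count all later occurrences in the epoch of each admitted item, using Lemma 4 with $\sigma_e=\min\{1,T\}u_e$.
3. At the end of the epoch, add the readings to $v$. Round each entry of $v$ down to a multiple of $Tu_e$. Discard the filters, the counters and the admitted set.

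We analyze this process without a space limit and show that it stays within budget on $\mathcal E$. The actual algorithm aborts if it would exceed the budget.

**The event $\mathcal E$.** Let $\xi_{i,e}$ be the error bound of the counter for item $i$ in epoch $e$, defined whether or not $i$ is admitted. Besides correctness of the tracker, $\mathcal E$ requires the following in every epoch:

- each filter's input satisfies $\sum_ix_i^r\le N$;
- each filter satisfies Lemma 3(b); and
- $\sum_i\xi_{i,e}^r=O(nu_e^r)$.

The last condition fails with probability $O(1/n)$, by Chebyshev's inequality. For the first, the $x_i$ are independent binomial variables whose means satisfy $\sum_i\mu_i^r\le n$. Since $\mathbb E\exp(x_i)\le\exp(2\mu_i)$, we have $\Pr[x_i-2\mu_i\ge t]\le\exp(-t)$. Chebyshev's inequality then gives $\sum_i(x_i-2\mu_i)_+^r=O(n)$ except with probability $O(1/n)$. This suffices for large $C_1$. A union bound gives $\Pr[\mathcal E]=1-n^{-\Omega(1)}$.

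**Space on $\mathcal E$.** After epoch $e$, the entry $v_i$ exceeds the frequency of $i$ so far by at most $\sum_{e'\le e}\xi_{i,e'}$. Hence $\|v\|_r=O(n^{1/r}u_e)$. The nonnegative integer vector $v/(Tu_e)$ therefore has sum $O(n/T^r)$ by integrality, and sum $O(n/T)$ by Hölder's inequality. By (2), it takes $O(nT^{-r}\log(2T))$ bits if $T\ge1$, and $O(n\log(2+1/T))$ bits if $T<1$.

During epoch $e$, the readings sum to $O(nu_e)$. If at most $A$ items are admitted, then by concavity their counters take
$$O\Big(A\log\Big(2+\frac{nu_e}{\sigma_eA}\Big)\Big)$$
bits in a prefix-free encoding. For $T<1$, take $A=n$. For $T\ge1$, take $A=\Theta(n/(T^2\log(2T)))$. Then the counters and the admitted set each take $O(A\log(2T))=O(n/T^2)$ bits. The filters also take $O(n/T^2)$ bits. All of this is within budget.

**Error.** Let $\Delta_{i,e}$ be the number of occurrences of $i$ in epoch $e$ that are not counted. It is zero if $T<1$.

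Suppose $T\ge1$. Among $d$ occurrences of $i$, a given filter receives at least $d/(2u_e)$, except with probability at most $4u_e/d$. By Lemma 3(a), the probability that its input satisfies the moment condition and yet it reports none of the first $d$ occurrences is $O(Tu_e/d)$. These events are independent for the three filters. Hence
$$\Pr[\mathcal E,\ \Delta_{i,e}>d]=O\big((Tu_e/d)^3\big),\qquad\text{so}\qquad\|\mathbf 1_{\mathcal E}\Delta_{i,e}\|_{L^2}=O(Tu_e).$$

By construction,
$$-\sum_e\xi_{i,e}\ \le\ f_i-v_i\ \le\ \sum_e(\Delta_{i,e}+Tu_e+\xi_{i,e}).$$
Summing geometric series gives
$$\|\mathbf 1_{\mathcal E}(v_i-f_i)\|_{L^2}=O(Tu),\qquad\|(v_i-f_i)_+\|_{L^{2p}}=O(\min\{1,T\}u).$$
Also $|v_i^p-f_i^p|=O\big(f_i^{p-1}|v_i-f_i|+(v_i-f_i)_+^p\big)$. So the left side of (8) is
$$O\Big(T^2u^2\sum_if_i^{2p-2}+nT^2u^{2p}\Big).$$
By (9) and $\sum_if_i^{2p-2}\le\|f\|_p^{2p-2}$, this is $O(\delta^2F_p^2)$. ∎

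## 4. The upper bound in Theorem 1

### 4.1 Streams of polynomial length

Let $b_0,b_1,\ldots:[n]\to\{0,1\}$ be independent hash functions, each with pairwise independent uniform values. Put $S_0=[n]$ and $S_{\ell+1}=\{i\in S_\ell:b_\ell(i)=1\}$. Let $\ell^*$ be least such that $n2^{-\ell^*}\le n^{\gamma/2}$. For a small constant $c>0$, set
$$n_\ell=\lceil100(\ell+1)^2n2^{-\ell}\rceil,\qquad\delta_\ell=c\varepsilon/(\ell+1)^2.$$
By Markov's inequality, $|S_\ell|\le n_\ell$ for all $\ell$, except with probability $0.02$. Abort if this fails.

For each $\ell<\ell^*$, run an independent copy of Proposition 5 with accuracy $\delta_\ell$ on the updates in $S_\ell$. Rename items by their rank in $S_\ell$, so that the universe is $[n_\ell]$. Call the output $v^\ell$. Count the items of $S_{\ell^*}$ exactly. Output
$$\widehat F=2^{\ell^*}\sum_{i\in S_{\ell^*}}|f_i|^p+\sum_{\ell<\ell^*}2^\ell\sum_{i\in S_\ell}(1-2b_\ell(i))\,|v_i^\ell|^p.$$

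**Correctness.** With $f_i$ in place of $v_i^\ell$, this expression telescopes to $F_p$. Hence $\widehat F-F_p=\sum_\ell E_\ell$, where
$$E_\ell=2^\ell\sum_{i\in S_\ell}(1-2b_\ell(i))\big(|v_i^\ell|^p-|f_i|^p\big).$$

Let $\mathcal E_\ell$ be the event that $|S_\ell|\le n_\ell$ and that the event of Proposition 5 holds for copy $\ell$. The function $b_\ell$ is independent of $(S_\ell,v^\ell,\mathcal E_\ell)$, so the cross terms in $E_\ell^2$ have mean zero. By Cauchy–Schwarz and (8),
$$\mathbb E\big[\mathbf 1_{\mathcal E_\ell}|E_\ell|\ \big|\ S_\ell\big]=O\Big(\delta_\ell\,2^\ell\sum_{i\in S_\ell}|f_i|^p\Big).$$
Averaging over $S_\ell$ gives $O(\delta_\ell F_p)$, and summing over $\ell$ gives $O(c\varepsilon F_p)$.

Every $n_\ell$ is $n^{\Omega(1)}$, so all the events $\mathcal E_\ell$ hold with probability at least $0.98-o(1)$. For small $c$, Markov's inequality gives $|\widehat F-F_p|\le\varepsilon F_p$ with probability at least $0.9$.

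**Space.** We have $\log(1+\lambda a)\le\lambda\log(1+a)$ for $\lambda\ge1$. Therefore copy $\ell$ uses
$$O\big((\ell+1)^62^{-\gamma\ell}\big)\cdot n\log(1+\varepsilon^{-2}n^{-2/p})$$
bits. The sum over $\ell$ is $O(n\log(1+\varepsilon^{-2}n^{-2/p}))$. The exact counts and the hash functions take $o(n^\gamma)$ bits.

### 4.2 Streams of arbitrary length

Let $R$ be the least power of two that is at least $(n/\varepsilon)^4$. We reduce to streams of length at most $4R^2$.

Divide the stream into phases $j=0,1,\ldots$. In phase $j$, toss a coin of bias $R^{-j}$ at each update, and end the phase at the $R^2$-th head. Instance $j$ of the short-stream algorithm, with accuracy $\varepsilon/2$, runs during phases $j-1$ and $j$. Using separate coins, it receives each update with probability $R^{-j}$, and it stops after receiving $4R^2$ updates. If the last update lies in phase $J$, output $R^{Jp}$ times the answer of instance $J$. Abort if the phase number exceeds $\log m$.

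Only two instances run at a time. The additional space is $O(\log R+\log\log m)$.

Let $M\ge1$ be the actual stream length, and let $\tau_j$ be the end of phase $j$, extending the coin tosses indefinitely. Chebyshev's inequality gives $\tau_j\in[R^{j+2}/2,2R^{j+2}]$ with probability $1-O(1/R)$. Fix phase coins for which this holds whenever $|j-\log_RM|\le6$. Then $\log_RM-3<J\le\log_RM$.

If $J=0$, the answering instance sees the whole stream. Otherwise $R^{J+1}/2\le M\le2R^{J+2}$, and instance $J$ starts after at most $2R^J\le4M/R$ updates. Let $x$ be the frequency vector of the updates sampled for it. With probability $1-o(1)$ there are at most $4R^2$ of them, and
$$\mathbb E\|R^Jx-f\|_1\le4M/R+\sqrt{nMR^J}=O\big(M\sqrt{n/R}\big)=o(\varepsilon\|f\|_p).$$
The last step uses $\|f\|_p\ge M/n$. So the output is correct with probability at least $0.9-o(1)$.

For $\varepsilon\ge1/n$, the short streams have polynomial length and Section 4.1 applies. For $\varepsilon<1/n$, count them exactly, using $O(n\log R)=O(n\log(1+\varepsilon^{-2}n^{-2/p}))$ bits. Alternatively, by (2), all of $f$ can be stored in $O(n\log(1+m/n))$ bits. Taking the cheaper option proves the upper bound. ∎

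## 5. The lower bound in Theorem 1

Woodruff and Zhou [WZ] prove that $\Omega(n^{1-2/p}\varepsilon^{-2})$ bits are necessary for $\varepsilon=\Omega(n^{-1/p})$. They assume success probability $9/10$, which is equivalent to $2/3$ by taking medians. Their hard streams have length $n+O(n^{1/p})\le2n$. By monotonicity, $\Omega(n)$ bits are necessary for all smaller $\varepsilon$.

Put $Q=\lfloor c\min\{\varepsilon^{-1}n^{-1/p},m/n\}\rfloor$, where $c>0$ is a small constant. For the first term of Theorem 1, it remains to prove a bound of $\Omega(n\log Q)$ when $Q\ge8$.

Alice has a uniform $x\in\{0,\ldots,Q-1\}^n$. She runs the algorithm on $x$ and sends its state, together with $\lfloor F_p(x)\rfloor$, which takes $O(\log(nQ))$ bits. Given $i$, Bob appends $K=\lceil Qn^{1/p}\rceil$ copies of $i$. The total length is at most $m$. The new moment is
$$F_p(x)+(K+x_i)^p-x_i^p=O(K^p).$$
Successive values of $(K+a)^p-a^p$ differ by at least $pK^{p-1}$, while the permitted error is $O(\varepsilon K^p)=O(cK^{p-1})$. For small $c$, Bob therefore recovers $x_i$ with probability $2/3$. By Fano's inequality and the independence of the coordinates, the message has at least $n(\frac23\log Q-1)$ bits. So the state has $\Omega(n\log Q)$ bits.

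Finally, given $2^j$ copies of a single item, with $0\le j\le\log m$, the algorithm determines $j$ with probability $2/3$. Fano's inequality gives $\Omega(\log\log m)$. This completes the proof of Theorem 1. ∎

## 6. Turnstile streams: proof of Theorem 2

The upper bound follows from [G] and from storing $f$ exactly. For $\varepsilon<(\log n)^{-p/(2p-4)}$, the term $\varepsilon^{-2}$ dominates and the lower bound follows from (1). So assume that $\varepsilon\ge(\log n)^{-p/(2p-4)}$ and $m\ge n^{60}$. We prove a lower bound of $\Omega(d\log m)$, where
$$d=c\,n^\gamma\varepsilon^{-4/p}\ln n$$
and $c>0$ is a small constant.

### 6.1 A Gaussian testing problem

Let $g\sim N(0,I_n)$, $\mu=1+\mathbb E|g_1|^p$ and $\beta=4\mu+5$. For a large constant $A$, put $s=A/\varepsilon^2$ and $\lambda=(n/s)^{1/p}$. For $b\in\{0,1\}$, let $V_b$ be $\lambda$ times a vector of independent Poisson variables with mean
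$$q_b=(1+b\beta\varepsilon)s/n,$$
independent of $g$.

The terms $|g_i+V_{b,i}|^p$ are independent. They have mean $\mu+b\beta\varepsilon+O(q_b+1/\lambda)$ and second moment $O(n/s)$. So, for large $A$, Chebyshev's inequality gives
$$\Pr\big[\,|F_p(g+V_b)/n-\mu-b\beta\varepsilon|\le\varepsilon/2\,\big]\ge0.99.\tag{10}$$
Moreover, $(1+\varepsilon)(\mu+\varepsilon)<(1-\varepsilon)(\mu+(\beta-1)\varepsilon)$. On the event in (10), a $(1\pm\varepsilon)$-approximation therefore determines $b$, even if the moment is first perturbed by $o(\varepsilon n)$.

**Lemma 6.** Let $0\prec P\preceq I$ with $\operatorname{tr}P\le d$, and let $G\sim N(0,P^{-1})$ be independent of $V_0,V_1$. If $c$ is small enough, then $\mathrm{TV}(G+V_0,G+V_1)\le0.02$.

*Proof.* For a large constant $K$, let $H=\{i:P_{ii}>Kd/n\}$, so that $|H|\le n/K$. The Kullback–Leibler divergence between the restrictions of $V_1$ and $V_0$ to $H$ is at most
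$$|H|(q_1-q_0)^2/q_0\le\beta^2A/K.$$
Choose $K\ge2$ so that, by Pinsker's inequality, their total variation distance is at most $0.01$.

It remains to show that the spikes outside $H$ are undetectable. Choose $c$ small enough that, for $i,j\notin H$,
$$\lambda^2|P_{ij}|\le\lambda^2Kd/n=cKA^{-2/p}\ln n\le(\gamma/4)\ln n.$$
Let $J,J'$ be independent and uniform in $[n]\setminus H$. We use the $\chi^2$ formula for Gaussian mixtures, the inequality $|e^x-1|\le|x|e^{|x|}$, and $\|P\|_F^2\le\operatorname{tr}P\le d$. They give
$$\chi^2(G+\lambda e_J\,\|\,G)=\mathbb E\exp(\lambda^2P_{JJ'})-1
\le n^{\gamma/4}\lambda^2\frac{\|P\|_F}{n/2}\le n^{-\gamma/4+o(1)}.$$
So adding one random spike changes the law of $G$ by $n^{-\Omega(1)}$ in total variation.

Outside $H$, the vector $V_b$ is a sum of a Poisson number of independent copies of $\lambda e_J$. The mean of that number is $O(s)=\log^{O(1)}n$. Adding an independent vector cannot increase total variation. We may therefore remove these spikes one at a time, at a total cost of $o(1)$. ∎

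### 6.2 From a streaming algorithm to the testing problem

Consider a correct algorithm using $S$ bits. At a cost of $O(\log m)$ bits, which is negligible here, assume that its state includes a step counter and that it freezes after $m$ steps.

Put $R=\lfloor m^{1/3}\rfloor\ge n^{20}$ and $\sigma=R^{2/5}$. Draw $b$ uniformly, and independently draw standard Gaussian vectors $X_1,\ldots,X_R\in\mathbb R^n$. Set
$$Y=\sigma(g+V_b)-\sum_jX_j.$$
Feed the algorithm the integer vectors $\lfloor RX_1\rfloor,\ldots,\lfloor RX_R\rfloor,\lfloor RY\rfloor$, each as a canonical sequence of unit updates.

The expected length is $O(nR^2)=o(m)$. The final vector, divided by $R\sigma$, differs from $g+V_b$ by at most $2/\sigma$ in each coordinate. By (10), the output determines $b$ with probability greater than $0.65$. Fix the algorithm's coins so that this still holds.

Let $\Pi$ be the sequence of states reached after each of the first $R$ blocks. It is independent of $(b,g,V_b)$, and the output is a function of $(\Pi,Y)$. Each value of $\Pi$ restricts $(X_1,\ldots,X_R)$ to a product set, so the $X_j$ are independent given $\Pi$. Let $\mu_j$ and $\Sigma_j\succ0$ be their conditional means and covariances. Define
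$$\Sigma=\frac1R\sum_j\Sigma_j,\qquad P=(I+R^{1/5}\Sigma)^{-1}.$$

**Small space forces small trace.** Gaussians maximize entropy for a given covariance, and $\ln\det$ is concave. Hence, in nats,
$$RS\ \ge\ I(X_1,\ldots,X_R;\Pi)\ \ge\ -\tfrac12\sum_j\mathbb E\ln\det\Sigma_j\ \ge\ -\tfrac R2\,\mathbb E\ln\det\Sigma.$$
Also $\mathbb E\operatorname{tr}\Sigma\le n$. The eigenvalues $\kappa_a$ of $\Sigma$ therefore satisfy
$$\mathbb E\sum_a(\kappa_a-1-\ln\kappa_a)\le2S.$$
Every summand is nonnegative, and a summand is at least $\frac1{10}\ln R-1$ if $\kappa_a\le R^{-1/10}$. Each such eigenvalue contributes at most $1$ to $\operatorname{tr}P$. Every other eigenvalue contributes at most $R^{-1/10}\le1/n$. Thus
$$\mathbb E\operatorname{tr}P=O(1+S/\log m).\tag{11}$$

**The noise in the last block is nearly Gaussian.** We use Lindeberg's replacement method. Given $\Pi$, take independent $G_j\sim N(\mu_j,\Sigma_j)$. For any measurable $\phi:\mathbb R^n\to[0,1]$, the function $x\mapsto\mathbb E\,\phi(\sigma g-x)$ has third derivative $O(\sigma^{-3})$ in every unit direction. This follows by differentiating the Gaussian density.

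Replace the $X_j$ by the $G_j$ one at a time, and expand to second order about $\mu_j$. The first two moments agree, so given $\Pi$,
$$\mathrm{TV}\Big(\sigma g-\sum_jX_j,\ \sigma g-\sum_jG_j\Big)
=O(\sigma^{-3})\sum_j\mathbb E\big[\|X_j-\mu_j\|_2^3+\|G_j-\mu_j\|_2^3\ \big|\ \Pi\big].$$
The Gaussian third moment is $O((\operatorname{tr}\Sigma_j)^{3/2})$, which is at most a constant times the other third moment. Also $\mathbb E\|X_j-\mu_j\|_2^3\le8\,\mathbb E\|X_j\|_2^3=O(n^{3/2})$. Averaged over $\Pi$, the distance is therefore $O(Rn^{3/2}/\sigma^3)=o(1)$.

Up to this error and a shift determined by $\Pi$, the vector $Y/\sigma$ has the law of $V_b+N(0,P^{-1})$. By Lemma 6, the probability of determining $b$ is at most
$$\tfrac12+\tfrac12\big(0.02+\Pr[\operatorname{tr}P>d]\big)+o(1).$$
Since this probability exceeds $0.65$, we have $\Pr[\operatorname{tr}P>d]\ge1/4$. Now (11) gives $S=\Omega(d\log m)$. ∎

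**Remark.** Lemma 6 also closes the gap in sketching dimension left in [GW], for constant failure probability. Given a real linear sketch with at most $d-1$ rows, let $P_0$ be the orthogonal projection onto its row space, and take $P=P_0+(I-P_0)/n$. Then $P_0(G+V_b)$ has the same law as $P_0(g+V_b)$, so the sketch cannot determine $b$.
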